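\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\ge_T}
\newcommand{\te}{=_T}
\newcommand{\res}{\mathord{\upharpoonright}}

\title{Five Tukey Classes beyond $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Todor\v{c}evi\'{c} proved that, consistently, the directed sets of size at most $\omega_1$ fall into just five Tukey classes. We lift this theorem to the successor of an arbitrary regular uncountable cardinal $\theta$. Relative to a supercompact cardinal, it is consistent that every $\theta$-directed set of cofinality at most $\theta^+$ is Tukey equivalent to $1$, $\theta$, $\theta^+$, $\theta\times\theta^+$ or $[\theta^+]^{<\theta}$. For $\theta=\omega_1$ the model satisfies CH and has exactly ten classes below $\omega\times[\omega_2]^{\le\omega}$. In contrast, it is shown in ZFC that there is a class strictly between $[\omega_1]^{<\omega}\times[\omega_2]^{\le\omega}$ and $[\omega_2]^{<\omega}$. As an application, $\theta^+\to(\theta^+,\theta\cdot\omega)^2$ is consistent for a supercompact $\theta$.
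\end{abstract}

\maketitle

\section{Introduction}

For directed sets $P$ and $Q$, write $P\tr Q$, and call $Q$ a \emph{Tukey quotient} of $P$, when some map from $P$ to $Q$ sends every cofinal set to a cofinal set. When also $Q\tr P$ we write $P\te Q$. The classes of this equivalence relation are the \emph{Tukey classes}, or cofinal types. They originate in Tukey's work on convergence \cite{Tukey}, and the basic problem about them is to list the classes of a given size.

There are five evident classes of size at most $\omega_1$, those of $1$, $\omega$, $\omega_1$, $\omega\times\omega_1$ and $[\omega_1]^{<\omega}$. Answering a question of Isbell \cite{Isb}, Todor\v{c}evi\'{c} \cite{Tod1} proved that under PFA there are no others, while under CH there are $2^{\omega_1}$. His examples are the posets $\K(S)$ of compact subsets of a set $S\subseteq\omega_1$, ordered by inclusion. The Tukey classes of these posets were analyzed by Gartside and Mamatelashvili \cite{GM}.

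Kuzeljevi\'{c} and Todor\v{c}evi\'{c} \cite{KT} took up the problem at $\omega_2$. They isolated fourteen simple classes, namely the finite products of $\omega$, $\omega_1$, $\omega_2$, $[\omega_1]^{<\omega}$, $[\omega_2]^{\le\omega}$ and $[\omega_2]^{<\omega}$. Assuming GCH and the existence of a non-reflecting stationary set of ordinals of countable cofinality in $\omega_2$, they constructed directed sets $P$ and $P'$ with
\begin{gather}
\omega_1\times\omega_2<_T P<_T[\omega_2]^{\le\omega},\label{gap1}\\
[\omega_1]^{<\omega}\times[\omega_2]^{\le\omega}<_T P'<_T[\omega_2]^{<\omega}.\label{gap2}
\end{gather}
Shalev \cite{Sha} described the simple classes at every $\omega_n$, and determined under GCH which intervals between successive ones are empty. These constructions are counterparts of the CH half of Todor\v{c}evi\'{c}'s theorem. To our knowledge, no counterpart of the PFA half was known at any cardinal above $\omega_1$.

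Our main result supplies one at every successor of a regular uncountable cardinal $\theta$. Call a poset \emph{$\theta$-directed} if all its subsets of size less than $\theta$ are bounded. From a supercompact cardinal we build a model in which \emph{every $\theta$-directed set of cofinality at most $\theta^+$ is Tukey equivalent to one of}
\[ 1,\qquad \theta,\qquad \theta^+,\qquad \theta\times\theta^+,\qquad [\theta^+]^{<\theta} \]
(Corollary~\ref{five}). For $\theta=\omega$ this statement is Todor\v{c}evi\'{c}'s classification. For $\theta=\omega_1$ our model satisfies CH, and every Tukey quotient of $\omega\times[\omega_2]^{\le\omega}$ lies in one of the ten simple classes below it. In particular, ZFC does not provide a $P$ as in \eqref{gap1}. The interval \eqref{gap2} behaves in the opposite way: we find $P'$ in ZFC (Theorem~\ref{top}). So the fourteen simple classes never form a complete list.

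The classification follows from a dichotomy for $\theta$-complete ideals on $\theta^+$, which is stated in Section~\ref{background} and forced in Section~\ref{forcing}. The forcing draws on several sources. Adding a set whose points are separated by elementary submodels, and using systems of isomorphic models to obtain a chain condition, are ideas of Todor\v{c}evi\'{c} \cite{Tod1}. Iterations with such symmetric systems were developed by Asper\'{o} and Mota \cite{AM}. Iterating countably closed posets over a collapsed large cardinal goes back to Laver and Shelah \cite{LS}, and countable systems of uncountable models appear in that setting in \cite{AG}. We also use models of the kind introduced by Magidor \cite{Mag}, and Mitchell's strong genericity \cite{Mit}.

The difficulty is to preserve $\theta^+$. Take $\theta=\omega_1$. By the Milner--Rado paradox, countably many of the ideals to be treated can jointly cover every ordinal below $\omega_2$, so a single point cannot avoid all of them. We therefore let each model carry a point for only one ideal. Two conditions are then merged by a transfinite process which treats one point at a time, in order of height rather than in order of coordinate (Proposition~\ref{generic}).

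Section~\ref{structure} contains the classification and the ZFC examples. Applications are collected in Section~\ref{applications}. The main one is a model of $\theta^+\to(\theta^+,\theta+2)^2$ with $\theta$ uncountable.

\section{Definitions and Basic Properties}\label{background}

Throughout, $\theta$ is a regular uncountable cardinal, and $\chi$ is a regular cardinal large enough for the argument at hand.

\subsection{Tukey maps}
We use the following standard facts freely (see \cite{GM, Tod1}). We have $P\tr Q$ if and only if there is a \emph{Tukey map} $\psi:Q\to P$, that is, a map under which bounded sets have bounded preimages. A directed set is Tukey equivalent to each of its cofinal subsets. A finite product is the least upper bound of its factors. Cofinality does not increase on passing to a Tukey quotient, and $[\lambda]^{<\omega}$ is above every directed set of cofinality at most $\lambda$.

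\begin{lemma}\label{drop}
Let $\lambda$ be an infinite regular cardinal and suppose $\lambda\times Q\tr P$. Then $P\tr\lambda$ or $Q\tr P$.
\end{lemma}
\begin{proof}
Let $\psi:P\to\lambda\times Q$ be a Tukey map, and assume $P\not\tr\lambda$. Fix $q\in Q$, and for $i<\lambda$ let $p_i$ bound $\{p:\psi(p)\le(i,q)\}$. As $i\mapsto p_i$ is not a Tukey map, one element of $P$ is above $p_i$ for cofinally many $i$. That element bounds every $p$ for which the second coordinate of $\psi(p)$ is below $q$. So the second coordinate of $\psi$ is a Tukey map.
\end{proof}

\begin{lemma}\label{largest}
The poset $[\theta^+]^{<\theta}$ has cofinality $\theta^+$, and it is Tukey above every $\theta$-directed set of cofinality at most $\theta^+$.
\end{lemma}
\begin{proof}
Write each $\beta<\theta^+$ as the union of an increasing $\theta$-sequence of sets of size less than $\theta$. The sets used form a cofinal family, and no smaller family covers $\theta^+$. If $\{p_\alpha:\alpha<\theta^+\}$ is cofinal in a $\theta$-directed $P$, send each $p$ to some $\{\alpha\}$ with $p\le p_\alpha$. This is a Tukey map.
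\end{proof}

\subsection{The dichotomy}
Let $\F$ be a family of at most $\theta^+$ bounded subsets of $\theta^+$. Write $\I(\F)$ for the $\theta$-complete ideal generated by $\F$ and the singletons. A set $Y$ is \emph{orthogonal} to $\F$ if $|Y\cap F|<\theta$ for every $F\in\F$. A set $B\subseteq\theta^+$ is \emph{inside} $\F$ if $B\cap\beta\in\I(\F)$ for every $\beta<\theta^+$. Singletons are inside $\F$, and so is any union of fewer than $\theta$ sets inside $\F$. Consider the following two assertions about all such families $\F$.
\begin{itemize}
\item[$(*)_\theta$] Every $X\subseteq\theta^+$ either has a subset of size $\theta^+$ orthogonal to $\F$, or is the union of $\theta$ sets inside $\F$.
\item[$(**)_\theta$] If the set $\theta$ is not in $\I(\F)$, then it has a subset of size $\theta$ orthogonal to $\F$.
\end{itemize}
With $\omega$ in place of $\theta$, the first is the dichotomy underlying Todor\v{c}evi\'{c}'s classification. It suffices to verify it for $X=\theta^+$: it is trivial when $|X|\le\theta$, and otherwise we can pull $\F$ back along the increasing enumeration of $X$. The second assertion is needed only in Section~\ref{applications}.

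\section{Forcing the Dichotomy}\label{forcing}

This section is devoted to the following theorem.

\begin{theorem}\label{main}
Let $\kappa>\theta$ be $\kappa^+$-supercompact, with $2^\kappa=\kappa^+$. There is a $\theta$-directed closed poset with the $\kappa^+$-chain condition which forces $\theta^{<\theta}=\theta$, $\theta^+=\kappa$, $(*)_\theta$ and $(**)_\theta$.
\end{theorem}

Let $H=H(\kappa^+)$, and fix $\Phi:\kappa^+\to H$ taking every value cofinally often. We define posets $\PP_\alpha\subseteq H$ by recursion on $\alpha\le\kappa^+$. In each of them, $q$ extends $p$ if and only if $q\supseteq p$.

\subsection{Models and names}
Suppose $\xi<\kappa^+$ and $\PP_\xi$ has been defined. Put $\A_\xi=(H,\in,\Phi,\PP_\xi,\theta,\xi)$. Let $\N_\xi$ be the set of all $M\prec\A_\xi$ such that
\begin{itemize}
\item $\delta_M=M\cap\kappa$ is an inaccessible cardinal below $\kappa$, the \emph{height} of $M$;
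\item the transitive collapse of $M$ is $H(\delta_M^+)$;
\item every antichain of $\PP_\xi$ included in $M$ has size at most $\delta_M$.
\end{itemize}
Note that $|M|<\kappa$, $\xi\in M$ and $\theta<\delta_M$. If $M,M'\in\N_\xi$ have the same height, there is a unique $\in$-isomorphism $\pi_{M,M'}:M\to M'$. We call $M$ and $M'$ \emph{$\xi$-twins} if it is an isomorphism of substructures of $\A_\xi$.

By a \emph{name} we mean a set $\dot B\subseteq\kappa\times\PP_\xi$ belonging to $H$. Its value under a generic filter $G$ is $\{y:(y,r)\in\dot B\text{ for some }r\in G\}$. If $\Phi(\xi)$ is a $\kappa$-sequence of names whose $\beta$th term is a subset of $\beta\times\PP_\xi$ for each $\beta$, call that term $\dot F^\xi_\beta$. Otherwise let every $\dot F^\xi_\beta$ be empty. Let $\dot\I_\xi$ denote the $\theta$-complete ideal generated, in the extension by $\PP_\xi$, by the sets $\dot F^\xi_\beta$ and the singletons. Let $\B_\xi$ be the set of names $\dot B$ such that every condition of $\PP_\xi$ forces $\dot B\cap\beta\in\dot\I_\xi$ for all $\beta<\kappa$.

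\subsection{Conditions}
A condition of $\PP_\alpha$ is a set of \emph{entries}. There are four kinds, which we regard as tagged so that they cannot be confused:
\begin{itemize}
\item \emph{collapse entries} $(\gamma,i,\eta)$, where $\eta<\gamma<\kappa$ and $i<\theta$;
\item \emph{nodes} $(\xi,M,x)$, where $\xi<\alpha$, $M\in\N_\xi$, and either $\delta_M\le x<\kappa$ or $x$ is a fixed hereditarily finite non-ordinal $*$;
\item \emph{free points} $(\xi,x)$, where $\xi<\alpha$ and $x<\theta$;
\item \emph{promises} $(\xi,\beta,e)$, where $\xi<\alpha$, $\beta<\kappa$ and $e\in[\kappa]^{<\theta}$.
\end{itemize}
In the last three cases $\xi$ is the \emph{level} of the entry. The height of a node is the height of its model. For a set $p$ of entries, $p\res\xi$ consists of its collapse entries and its entries of level below $\xi$. We say that $(\xi,x)$ is a \emph{point} of $p$ if it is a free point in $p$, or if $x\ne*$ and some node $(\xi,M,x)$ is in $p$. In the second case the node \emph{carries} the point.

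We put $p\in\PP_\alpha$ if $p\res\xi\in\PP_\xi$ for all $\xi<\alpha$, and the following hold.
\begin{itemize}
\item[(C1)] Fewer than $\theta$ models occur in the nodes of $p$, and $p$ has fewer than $\theta$ entries which are not nodes. Its collapse entries form a partial function $(\gamma,i)\mapsto\eta$.
\item[(C2)] If $(\xi,M,x)\in p$ and $\zeta\in M\cap\xi$, then $(\zeta,M,*)\in p$.
\item[(C3)] If $(\xi,M,x),(\xi,M',x')\in p$ have the same height, then $x=x'$ and $M,M'$ are $\xi$-twins. Moreover $(\xi,\pi_{M,M'}(K),y)\in p$ for every node $(\xi,K,y)\in p$ with $K\in M$.
\item[(C4)] If $(\xi,K,x)\in p$ is a node and $p$ has a node of level $\xi$ and height $\delta>\delta_K$, then $K$ and $x$ belong to the model of some node of $p$ of level $\xi$ and height $\delta$.
\item[(C5)] If $(\xi,M,x)\in p$ is a node, $x\ne*$ and $\dot B\in M\cap\B_\xi$, then $p\res\xi\Vdash x\notin\dot B$.
\item[(C6)] If $(\xi,\beta,e)\in p$ is a promise and $(\xi,x)$ is a point of $p$ with $x\notin e$, then $p\res\xi\Vdash x\notin\dot F^\xi_\beta$.
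\end{itemize}
A model occurs only at levels which belong to it, so every condition has size less than $\kappa$. The poset $\PP_0$ is the L\'{e}vy collapse making $\kappa$ the successor of $\theta$. By (C4), all nodes of $p$ which carry a given point have the same height, and we call it the \emph{height of the point}. Clause (C2) ensures that a model carries a point at one level at most.

\subsection{Closure and chain condition}

\begin{lemma}\label{basic}
Let $\xi\le\alpha\le\kappa^+$.

(1) If $p\in\PP_\alpha$ and $q\in\PP_\xi$ extends $p\res\xi$, then $p\cup q\in\PP_\alpha$. Hence $\PP_\xi$ is a complete suborder of $\PP_\alpha$.

(2) The union of a directed family of fewer than $\theta$ conditions is a condition.
\end{lemma}
\begin{proof}
Both parts follow by induction on $\alpha$. In (1), $p\cup q$ agrees with $q$ at levels below $\xi$ and with $p$ at the other levels. In (2), clause (C1) holds as $\theta$ is regular, and the hypothesis of each other clause involves finitely many entries, which lie in one member of the family. In both cases the conclusions of (C2)--(C6) persist when entries are added.
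\end{proof}

So $\PP_\xi$ adds no sequences of ordinals of length less than $\theta$. Consequently `$\dot B\cap\beta\in\dot\I_\xi$' can be written using membership in the values of names and quantifiers over the ground model set $H$. The forcing relation for such statements is definable in $\A_\xi$, and therefore so is $\B_\xi$. Also, for $\zeta<\xi$ the structure $\A_\zeta$ is definable in $\A_\xi$ from $\zeta$.

\begin{lemma}\label{models}
Let $M\in\N_\xi$ have height $\delta$.

(1) For every $A\subseteq M$ with $|A|\le\delta$ there is a unique $A^*\in M$ with $A^*\cap M=A$. If $|A|<\delta$ then $A\in M$. Every member of $M$ of size less than $\kappa$ has size less than $\delta$ and is included in $M$.

(2) If $\zeta\in M\cap\xi$ then $M\in\N_\zeta$.

(3) If $M'\in\N_\xi$ has height $\delta$, then $M\cap\xi=M'\cap\xi$, and $\pi_{M,M'}$ is the identity on $M\cap M'$.

(4) If $M'$ is a $\xi$-twin of $M$ and $K\in M\cap\N_\xi$, then $K'=\pi_{M,M'}(K)$ is in $\N_\xi$ and is a $\xi$-twin of $K$. Moreover $\pi_{K,K'}=\pi_{M,M'}\res K$.
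\end{lemma}
\begin{proof}
Let $j:H(\delta^+)\to H$ be the inverse of the collapse of $M$. It is elementary, with critical point $\delta$ and $j(\delta)=\kappa$. This gives (1), with $A^*=j(j^{-1}[A])$. Part (2) holds because $\A_\zeta$ is definable from $\zeta$ and antichains of $\PP_\zeta$ are antichains of $\PP_\xi$.

For (3), use the well-order of $H$ given by $\Phi$. If $\xi>0$, the first surjection of $\kappa$ onto $\xi$ lies in both models, and it maps $\delta$ onto $M\cap\xi$ and onto $M'\cap\xi$. If $z\in M\cap M'$, the first subset $C$ of $\kappa$ coding $z$ lies in both models. Both collapses send $C$ to $C\cap\delta$. So $\pi_{M,M'}$ fixes $C$, and hence $z$.

In (4), part (1) gives $K\subseteq M$ and $K'=\pi_{M,M'}[K]$. As $K\prec M$, we have $K'\prec M'\prec\A_\xi$. The three requirements in the definition of $\N_\xi$ are preserved by isomorphisms between elementary substructures of $\A_\xi$ which fix the height.
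\end{proof}

\begin{lemma}\label{cc}
Each $\PP_\alpha$ has the $\kappa^+$-chain condition.
\end{lemma}
\begin{proof}
Let $U(p)$ consist of the levels of the entries of $p$, the models occurring in $p$, and the elements of those models. It has size less than $\kappa$. Since $\kappa^{<\kappa}=\kappa$, among any $\kappa^+$ conditions there are $\kappa^+$ whose sets $U(p)$ form a $\Delta$-system, with root $R$ say. Counting isomorphism types, we find two of these, $p$ and $p'$, and an $\in$-isomorphism $\sigma:U(p)\to U(p')$ such that:
\begin{itemize}
\item $\sigma$ is the identity on $R$;
\item applying $\sigma$ to the levels and models of the entries of $p$, and leaving their other coordinates unchanged, yields $p'$;
\item if $(\xi,M,x)\in p$ is a node and $\xi\in R$, then $M$ and $\sigma(M)$ are $\xi$-twins.
\end{itemize}
We check that $p\cup p'$ is a condition. At a level outside $R$, at most one of $p,p'$ has entries. At a level $\xi\in R$ they have the same heights and the same points, so only the last sentence of (C3) is in question. Let $(\xi,M,x)\in p$. If $(\xi,K,y)\in p'$ and $K\in M$, then $K\in R$, and so $(\xi,K,y)\in p$. Thus the union has no new nodes of level $\xi$ in $M$, and symmetrically none in $\sigma(M)$. The map $\pi_{M,\sigma(M)}=\sigma\res M$ matches these two sets of nodes. Together with (C3) for $p$ and $p'$, this gives (C3) for the union.
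\end{proof}

\begin{lemma}\label{addmodel}
Let $\xi<\kappa^+$.

(1) Every element of $H$ belongs to some $N\in\N_\xi$.

(2) If $p\in\PP_\alpha$, $p\in N\in\N_\xi$ and $\gamma\le\min(\alpha,\xi+1)$, then $p\cup\{(\zeta,N,*):\zeta\in N\cap\gamma\}$ is in $\PP_\alpha$.
\end{lemma}
\begin{proof}
Let $j:V\to W$ witness that $\kappa$ is $\kappa^+$-supercompact. As $|H|=\kappa^+$, the set $j[H]$ is in $W$. It is an elementary substructure of $j(\A_\xi)$ of height $\kappa$, and its collapse is $H(\kappa^+)^W$. By Lemma~\ref{cc}, the antichains of $j(\PP_\xi)$ included in it have size at most $\kappa$. So for every $a\in H$ we have $j(a)\in j[H]\in j(\N_\xi)$, and (1) follows by elementarity. Part (2) is immediate from $p\subseteq N$ and Lemma~\ref{models}(2).
\end{proof}

In particular, for $\xi<\alpha<\kappa^+$ we have $M\in\N_\xi$ if and only if $(\xi,M,*)$ is a node of some condition of $\PP_\alpha$. So $\N_\xi$ is definable in $\A_\alpha$ from $\xi$.

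\subsection{Amalgamation}
Let $N\in\N_\alpha$ and $s\in\PP_\alpha$. We say that $N$ is \emph{active} in $s$ if $(\xi,N,*)\in s$ for all $\xi\in N\cap\alpha$. By (C1) and Lemma~\ref{models}(1), the set $s\cap N$ has size less than $\delta_N$ and belongs to $N$. It need not be a condition.

Call $(\xi,x)$ \emph{safe for $s$} if, for every promise $(\xi,\beta,e)\in s$, either $x\in e$ or $s\res\xi\Vdash x\notin\dot F^\xi_\beta$. By (C6), every point of $s$ is safe for $s$. The treatment of nodes in the next lemma follows the amalgamation of symmetric systems in \cite{AM}.

\begin{lemma}\label{amalg}
Let $N\in\N_\alpha$ be active in $s\in\PP_\alpha$, and let $q\in\PP_\alpha\cap N$ include $s\cap N$. If every point of $q$ is safe for $s$, then $s$ and $q$ are compatible.
\end{lemma}
\begin{proof}
Let $\lambda=\delta_N$. For $\xi\in N\cap\alpha$, let $T_\xi$ be the set of models of the nodes of $s$ of level $\xi$ and height $\lambda$. These are $\xi$-twins of $N$. Set
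\[ w=s\cup q\cup\{(\xi,\pi_{N,N'}(K),x):(\xi,K,x)\text{ is a node of }q\text{ and }N'\in T_\xi\}. \]
The collapse entries $(\gamma,i,\eta)$ of $q$ have $\gamma<\lambda$, and those of $s$ with $\gamma<\lambda$ are in $q$. So (C1) holds. We verify the other clauses by induction on the level $\xi$. If $\xi\notin N$ then $w$ and $s$ have the same entries of level $\xi$, so assume $\xi\in N$. Below, nodes are of level $\xi$ unless we say otherwise.

Every node of $w$ of height less than $\lambda$ has the form $(\xi,\pi_{N,N'}(K),x)$ with $(\xi,K,x)\in q$ and $N'\in T_\xi$. For nodes of $s$ this follows from (C4), (C3) and $s\cap N\subseteq q$. If $N',N''\in T_\xi$, then $\pi_{N',N}$ and $\pi_{N'',N}$ agree on $N'\cap N''$, by Lemma~\ref{models}(3). Hence, for $K\in N'\in T_\xi$,
\begin{equation}\label{pattern}
(\xi,K,x)\in w\iff(\xi,\pi_{N',N}(K),x)\in q.
\end{equation}

(C2). Let $(\xi,K,x)\in q$, $N'\in T_\xi$ and $\zeta\in\pi_{N,N'}(K)\cap\xi$. By Lemma~\ref{models}(3), $\zeta\in K$. So $(\zeta,K,*)\in q$ and $N'\in T_\zeta$, which gives $(\zeta,\pi_{N,N'}(K),*)\in w$.

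(C3). For height $\lambda$ this is \eqref{pattern}. For a smaller height, the two models are $\pi_{N,N_0}(K_0)$ and $\pi_{N,N_1}(K_1)$, where $K_0,K_1$ occur in $q$. The isomorphism between them is obtained by composing $\pi_{N_0,N}$, $\pi_{K_0,K_1}$ and $\pi_{N,N_1}$. So (C3) follows from \eqref{pattern}, Lemma~\ref{models}(4) and (C3) for $q$.

Now let $M,M'$ be models of nodes of $s$ of the same height above $\lambda$, and let $(\xi,K,y)\in w\setminus s$ with $K\in M$. Choose $N_0\in T_\xi$ containing $K$. By (C4), $N_0$ belongs to the model $M_0$ of a node of $s$ of height $\delta_M$. Let $N_1=\pi_{M_0,M}(N_0)$ and $N_2=\pi_{M,M'}(N_1)$. Both are in $T_\xi$. As $\pi_{M_0,M}$ fixes $K$, we have $K\in N_1$. So $\pi_{M,M'}(K)=\pi_{N_1,N_2}(K)$, and the required node is in $w$ by \eqref{pattern}.

(C4). When both heights are below $\lambda$, transfer (C4) for $q$ along $\pi_{N,N'}$. When both are at least $\lambda$, use (C4) for $s$. In the remaining case the lower node belongs to some $N'\in T_\xi$, and $N'$ is included in a model of $s$ of the required height.

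(C5). Let $(\xi,K,x)\in q$ with $x\ne*$, let $N'\in T_\xi$, and write $\pi=\pi_{N,N'}$. As $N$ and $N'$ are $\xi$-twins, $\pi(q\res\xi)$ is a condition of $\PP_\xi$ which forces $x\notin\dot B$ for all $\dot B\in\pi(K)\cap\B_\xi$. The map $\pi$ fixes the entries of $q\res\xi$ other than nodes. It sends a node $(\zeta,L,y)$ of $q\res\xi$ to $(\zeta,\pi(L),y)$, which is in $w$ because $N'\in T_\zeta$. So $w\res\xi$ extends $\pi(q\res\xi)$.

(C6). Every point of $w$ is a point of $s$ or of $q$, and so is safe for $s$. Let $(\xi,\beta,e)$ be a promise of $q$, so that $\beta<\lambda$. A point $(\xi,x)$ of $w$ with $x<\lambda$ is a point of $q$. If $x\ge\lambda$, then every condition forces $x\notin\dot F^\xi_\beta$.
\end{proof}

\subsection{Preservation of $\kappa$}
The next proposition is the core of the argument.

\begin{prop}\label{generic}
Let $\alpha<\kappa^+$, and let $N\in\N_\alpha$ be active in $s_0\in\PP_\alpha$. Then $s_0$ is compatible with a member of every dense subset of $\PP_\alpha\cap N$.
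\end{prop}

Since $N$ stays active in all extensions of $s_0$, it follows that $s_0$ forces the generic filter to meet every dense subset of $\PP_\alpha\cap N$ from the ground model.

Before the proof we record a consequence, for use in the induction. Given $N$, call $r\in\PP_\xi\cap N$ a \emph{reduction} of $t\in\PP_\xi$ if every extension of $r$ in $\PP_\xi\cap N$ is compatible with $t$. By elementarity, two compatible conditions in $N$ have a common extension in $N$.

\begin{lemma}\label{reduction}
Suppose Proposition~\ref{generic} holds for $\xi$. Let $N\in\N_\xi$ be active in $t\in\PP_\xi$, and let $r\in\PP_\xi\cap N$ be compatible with $t$. Then some reduction of $t$ includes $r\cup(t\cap N)$.
\end{lemma}
\begin{proof}
Let $a=r\cup(t\cap N)$, an element of $N$. Consider the $u\in\PP_\xi\cap N$ such that no extension of $u$ includes $a$, or $u$ is incompatible with $t$, or $u$ is a reduction of $t$ which includes $a$. By elementarity they form a dense subset of $\PP_\xi\cap N$. A common extension of $r$ and $t$ is compatible with one of them, and that one must be of the third kind.
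\end{proof}

\begin{proof}[Proof of Proposition~\ref{generic}]
Assume the proposition for all $\xi<\alpha$ and all models in $\N_\xi$. Let $\lambda=\delta_N$. Inside the given dense set choose a maximal antichain $A$ of $\PP_\alpha\cap N$. Then $|A|\le\lambda$, and by elementarity $A^*$ is a maximal antichain of $\PP_\alpha$. Extending $s_0$, we may assume that it includes a member of $A^*$.

Choose an increasing continuous chain $\langle Z_\delta:\delta<\lambda\rangle$ of elementary submodels of $H(\chi)$, each of size less than $\lambda$, such that
\[ s_0,N,\A_\alpha\in Z_0,\qquad \theta\cup\delta\subseteq Z_\delta,\qquad [Z_\delta]^{<\theta}\subseteq Z_{\delta+1}. \]
By Lemma~\ref{models}(1) there is a function $h\in N$ with domain $\kappa$ such that $h(\delta)=Z_\delta\cap N$ for all $\delta<\lambda$. Suppose $K\in N$ is the model of a node and $h\in K$. Then $h(i)\subseteq K$ for every $i<\delta_K$. As $\delta_K$ is regular and above $\theta$, we get
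\begin{equation}\label{informed}
Z_{\delta_K}\cap N\subseteq K\quad\text{and}\quad[Z_{\delta_K}]^{<\theta}\subseteq Z_{\delta_K}.
\end{equation}
Note also that if a condition belongs to $Z_\delta$, then so do its promises and their levels, because there are fewer than $\theta$ of them.

For $\gamma\in N\cap(\alpha+1)$, call $(s,q)$ a \emph{good $\gamma$-pair} if
\begin{itemize}
\item[(G1)] $s\in\PP_\gamma$, $N$ is active in $s$, $q\in\PP_\gamma\cap N$, and $s\cap N\subseteq q$;
\item[(G2)] every point of $q$ which is not safe for $s$ is carried by a node of $q$ whose model $K$ satisfies $h\in K$ and $s\in Z_{\delta_K}$.
\end{itemize}
We refer to the points in (G2) as the \emph{unsafe points} of the pair. We will show, by induction on $\gamma$, that \emph{the two members of a good $\gamma$-pair are compatible}.

This will suffice. Indeed, let $a\in N$ be the set of levels in $N$ at which $s_0$ has a promise. Consider the following property of a condition $q\in\PP_\alpha$:
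\begin{quote}
$q$ includes $s_0\cap N$ and a member of $A^*$, and every point of $q$ with level in $a$ is a point of $s_0\cap N$ or is carried by a node of $q$ whose model contains $h$.
\end{quote}
Its parameters are in $N$. The condition $s_0$ has it, by (C3) and (C4): a point $(\xi,x)$ with $\xi\in a$ is a point of $s_0\cap N$ when $x<\lambda$, and otherwise is carried by a node whose model contains $N$. So some $q\in N$ has the property. Then $(s_0,q)$ is a good $\alpha$-pair, and $q$ extends a member of $A^*\cap N=A$, as required.

\begin{claim}\label{limits}
The coordinatewise union of an increasing sequence of fewer than $\theta$ good $\gamma$-pairs is a good $\gamma$-pair.
\end{claim}
\begin{proof}
Let $(s,q)$ be the union of the pairs $(s_i,q_i)$. Clause (G1) is clear. An unsafe point of $(s,q)$ is an unsafe point of $(s_i,q_i)$ for all large $i$, and its height $\delta$ does not depend on $i$. So $s_i\in Z_\delta$ for all large $i$, and $s\in Z_\delta$ by \eqref{informed}.
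\end{proof}

Now fix $\gamma$, and assume that good $\xi$-pairs are compatible for all $\xi\in N\cap\gamma$. Let $(s,q)$ be a good $\gamma$-pair with an unsafe point. Choose an unsafe point $(\xi,x)$ whose height $\delta$ is least. We are going to extend $(s,q)$ to a good $\gamma$-pair in which this point is safe.

By (G2) we have $s\in Z_\delta$, and there is a node $(\xi,M,x)\in q$ with $h\in M$. We may assume that $q$ has a node of level $\xi$ and height above $\delta$. If not, add one by Lemma~\ref{addmodel}, applied inside $N$; this creates no points, so the pair stays good. Let $\varepsilon$ be the least such height, and let $L\ni M$ be the model of a node of $q$ of level $\xi$ and height $\varepsilon$. Then $h\in L$, $x<\varepsilon$, and $L$ is active in $q\res\xi\in\PP_\xi$.

Write $t=s\res\xi$, and let $\dot F$ be the union of the names $\dot F^\xi_\beta$ over all promises $(\xi,\beta,e)\in s$. It is forced that $\dot F\in\dot\I_\xi$. As $s$ has a promise of level $\xi$, every $Z_{\delta'}$ which contains $s$ contains $\xi$ and $t$. So $(t,q\res\xi)$ is a good $\xi$-pair, and $t$ is compatible with $q\res\xi$.

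\begin{claim}\label{avoid}
Some common extension of $t$ and $q\res\xi$ in $\PP_\xi$ forces $x\notin\dot F$.
\end{claim}
\begin{proof}
For $y<\lambda$, let $R_y$ be the set of reductions $r$ of $t$ such that every common extension of $r$ and $t$ forces $y\in\dot F$. Let $A_y$ be maximal among the antichains included in $R_y$. Then $|A_y|\le\lambda$, so there is a name $\dot B\in N$ with
\[ \dot B\cap N=\{(y,r):y<\lambda,\ r\in A_y\}. \]
All these choices can be made in $Z_\delta$. Then $\dot B\in M$, by \eqref{informed}.

We show that $\dot B\in\B_\xi$. If not, by elementarity there are $r\in\PP_\xi\cap N$ and $\beta<\lambda$ with $r\Vdash\dot B\cap\beta\notin\dot\I_\xi$. As $r$ forces $\dot B\ne\emptyset$, elementarity shows that $r$ is compatible with a member of some $A_y$, and hence with $t$. Let $G$ be $\PP_\xi$-generic with $r,t\in G$, and let $y\in\dot B^G\cap\beta$. The conditions in $N$ which extend a member of $A_y$ or force $y\notin\dot B$ are dense in $\PP_\xi\cap N$. By the proposition for $\xi$, the filter $G$ contains one of them. So $G$ meets $A_y$, and $y\in\dot F^G$. Thus $\dot B^G\cap\beta\subseteq\dot F^G$, contrary to the choice of $r$.

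Now (C5) gives $q\res\xi\Vdash x\notin\dot B$. By Lemma~\ref{reduction}, some reduction $r$ of $t$ extends $q\res\xi$. It is incompatible with every member of $A_x$, so $r\notin R_x$. Hence some common extension of $r$ and $t$ forces $x\notin\dot F$.
\end{proof}

To maintain (G2), we need to find such an extension of $t$ inside $Z_\varepsilon$.

\begin{claim}\label{reflect}
Let $O\in Z_\varepsilon$ be a set of extensions of $t$ in $\PP_\xi$, and let $r\in\PP_\xi\cap N$ extend $q\res\xi$. If $r$ is compatible with a member of $O$, then it is compatible with a member of $O\cap Z_\varepsilon$.
\end{claim}
\begin{proof}
Consider the conditions in $\PP_\xi\cap N$ which are reductions of a member of $O$ or are incompatible with all members of $O$. They are dense in $\PP_\xi\cap N$, by Lemma~\ref{reduction}. In $Z_\varepsilon$ choose a function $f$ on $\lambda$ whose range is a maximal antichain of $\PP_\xi\cap N$ consisting of such conditions. Then $f^*\in Z_\varepsilon\cap N\subseteq L$, and the range of $f^*$ is a maximal antichain of $\PP_\xi$. So the conditions in $L$ which extend some $f(i)$ with $i<\varepsilon$ are dense in $\PP_\xi\cap L$.

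Let $w$ extend $r$ and a member of $O$. As $L$ is active in $w$, the proposition for $\xi$ and $L$ shows that $w$ is compatible with $f(i)$ for some $i<\varepsilon$. Then $f(i)$ is a reduction of some $o\in O$. Since $f(i)\in Z_\varepsilon$, we can take $o\in Z_\varepsilon$. Finally, $r$ and $f(i)$ have a common extension in $N$, and it is compatible with $o$.
\end{proof}

\begin{claim}\label{step}
There is a good $\gamma$-pair $(s',q')$ with $s'\supseteq s$ and $q'\supseteq q$ such that $s'\res\xi\Vdash x\notin\dot F$.
\end{claim}
\begin{proof}
We build increasing sequences of conditions $t_n\in\PP_\xi\cap Z_\varepsilon$ and $r_n\in\PP_\xi\cap N$, for $n<\omega$, with $t_n$ and $r_n$ compatible. Let $r_0=q\res\xi$. By Claims~\ref{avoid} and~\ref{reflect}, there is $t_0\in Z_\varepsilon$ which extends $t$, forces $x\notin\dot F$ and is compatible with $r_0$.

Given $t_n$ and $r_n$, let $r_{n+1}$ be a reduction of $t_n$ which includes $r_n\cup(t_n\cap N)$. Let $b_n$ be the set of points $(\zeta,y)$ of $r_{n+1}$ with $\zeta\in Z_\varepsilon$ and $y<\varepsilon$. It has size less than $\theta$, so $b_n\in Z_\varepsilon$. Apply Claim~\ref{reflect} to $r_{n+1}$ and the set of extensions of $t_n$ which have every member of $b_n$ as a point. This gives such an extension $t_{n+1}\in Z_\varepsilon$ compatible with $r_{n+1}$.

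Let $s'=s\cup\bigcup_nt_n$ and $q'=q\cup\bigcup_nr_n$. As $\theta$ is uncountable, these are conditions, (G1) holds, and $s'\in Z_\varepsilon$. To check (G2), let $(\zeta,y)$ be an unsafe point of $(s',q')$. It is enough to find a node of $q'$ which carries it, has height at least $\varepsilon$, and whose model contains $h$.

Suppose first that $\zeta\ge\xi$. Nothing was added at level $\zeta$, so $(\zeta,y)$ is an unsafe point of $(s,q)$, and it is not $(\xi,x)$. Let $(\zeta,K,y)\in q$ be as in (G2). By the minimality of $\delta$ we have $\delta_K\ge\delta$. If $\zeta=\xi$ then $y\ne x$, so $\delta_K\ne\delta$ by (C3). If $\zeta>\xi$ then $\xi\in Z_{\delta_K}\cap N\subseteq K$, so $(\xi,K,*)\in q$ by (C2), and again $\delta_K\ne\delta$ by (C3). In either case $q$ has a node of level $\xi$ and height $\delta_K>\delta$. Thus $\delta_K\ge\varepsilon$.

Suppose next that $\zeta<\xi$. Since $s'$ has a promise of level $\zeta$, we have $\zeta\in Z_\varepsilon\cap N\subseteq L$, and so $(\zeta,L,*)\in q$. If $y<\varepsilon$, then $(\zeta,y)$ would lie in some $b_n$. It would then be a point of $s'$, and hence safe. So $y\ge\varepsilon$. By (C3) and (C4), the point has height above $\varepsilon$ and is carried by a node of $q'$ whose model contains $L$. That model contains $h$.
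\end{proof}

We can now finish the induction on $\gamma$. Starting from any good $\gamma$-pair, apply Claim~\ref{step} repeatedly, and take unions at limit stages by Claim~\ref{limits}. Suppose that this goes on for $\theta$ steps. At each limit $i<\theta$, record the point treated at step $i$ and a promise witnessing that it is unsafe. Both were already present at some stage before $i$. Each stage has fewer than $\theta$ points and promises, so by Fodor's lemma the same record is made at two limits $i<i'$. But from step $i+1$ onward, that promise no longer witnesses that the point is unsafe. This is a contradiction. So before stage $\theta$ we reach a good pair with no unsafe points. Its members are compatible by Lemma~\ref{amalg}, and hence so are those of the original pair.
\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\PP=\PP_{\kappa^+}=\bigcup_{\alpha<\kappa^+}\PP_\alpha$. By Lemmas~\ref{basic} and~\ref{cc}, it is $\theta$-directed closed and has the $\kappa^+$-chain condition. Let $G$ be generic, and write $G_\alpha=G\cap\PP_\alpha$. By the chain condition, every subset of $\kappa\times\kappa$ in $V[G]$ has a $\PP_\alpha$-name in $H$ for some $\alpha<\kappa^+$.

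Suppose $p\in\PP_\alpha$ forces that such a name $\dot g$ is a function from $\mu<\kappa$ to $\kappa$. Choose $N\in\N_\alpha$ containing $p$, $\mu$ and $\dot g$, and make $N$ active by Lemma~\ref{addmodel}. By Proposition~\ref{generic}, the resulting condition forces the range of $\dot g$ into $\delta_N$. So $\kappa$ remains regular. Because of $\PP_0$ it becomes $\theta^+$. No sequences of length less than $\theta$ are added, so $\theta^{<\theta}=\theta$ in $V[G]$.

In $V[G]$, let $\F$ be a family of at most $\kappa$ bounded subsets of $\kappa$. Adding the empty set, we can list it as $\langle F_\beta:\beta<\kappa\rangle$ with $F_\beta\subseteq\beta$. By the choice of $\Phi$, there is $\xi$ such that each $F_\beta$ is the value of $\dot F^\xi_\beta$. Let $Y$ be the set of $x$ such that $(\xi,x)$ is a point of a condition in $G$. To any condition $p$ we may add the promise $(\xi,\beta,e)$, where $e$ is the set of $x$ such that $(\xi,x)$ is a point of $p$. By (C6), this forces $Y\cap F_\beta\subseteq e$. So $Y$ is orthogonal to $\F$.

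Suppose $\kappa$ is not the union of $\theta$ sets inside $\F$. Then the same is true in $V[G_\xi]$, and is forced by some $p_0\in G_\xi$. Let $p\in\PP$ extend $p_0$, and let $\eta<\kappa$. Choose $N\in\N_\xi$ containing $p$ and $\eta$. As $|N|<\kappa$, the condition $p_0$ forces that $\delta_N$ and the values of the names in $N\cap\B_\xi$ do not cover $\kappa$. So there are $x\ge\delta_N$ and $t\in\PP_\xi$ extending $p\res\xi$ such that $N$ is active in $t$, and $t\Vdash x\notin\dot B$ for all $\dot B\in N\cap\B_\xi$. Since $p\subseteq N$, the set $p\cup t\cup\{(\xi,N,x)\}$ is a condition; for (C6), note that every promise $(\xi,\beta,e)\in p$ has $\beta<x$. By density, $Y$ is unbounded in $\kappa$. This proves $(*)_\theta$.

Finally suppose $\theta\notin\I(\F)$, and let $p_0\in G_\xi$ force $\theta\notin\dot\I_\xi$. Given $p\supseteq p_0$ and $\eta<\theta$, extend $p\res\xi$ to force that a particular $x\in\theta\setminus\eta$ lies outside $\dot F^\xi_\beta$ for every promise $(\xi,\beta,e)\in p$. Then add the free point $(\xi,x)$. By density $|Y\cap\theta|=\theta$, which proves $(**)_\theta$.
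\end{proof}

\section{Structure of the Tukey Classes}\label{structure}

\subsection{The classification}
The dichotomy yields somewhat more than the five classes announced in the introduction, as it also allows for finitely many factors below $\theta$. The empty product is $1$.

\begin{theorem}\label{classes}
Assume $(*)_\theta$. Let $R$ be a product of finitely many infinite regular cardinals below $\theta$, and suppose $R\times[\theta^+]^{<\theta}\tr P$. Then $P\te R'\times Q$, where $R'$ is the product of some of the factors of $R$, and $Q$ is one of $1$, $\theta$, $\theta^+$, $\theta\times\theta^+$ and $[\theta^+]^{<\theta}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{largest}, $P$ has cofinality at most $\theta^+$. Enumerate a cofinal set in type at most $\theta^+$, and discard each element which lies below an earlier one. What remains is cofinal. So we may assume that $P\subseteq\theta^+$ and that each set ${\downarrow}p=\{p'\in P:p'\le_Pp\}$ is bounded in $\theta^+$.

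Let $\rho:P\to R$ be the first coordinate of a Tukey map into $R\times[\theta^+]^{<\theta}$. For $r\in R$ put
\[ P_r=\{p\in P:\rho(p)\le r\}\quad\text{and}\quad\F_r=\{{\downarrow}p:p\in P_r\}. \]
Every subset of $P_r$ of size less than $\theta$ is bounded in $P$. Hence, for all $r,u\in R$, every subset of $P_u$ which belongs to $\I(\F_r)$ is bounded in $P$. Note that $|R|<\theta$. There are two cases.

Suppose first that there is $u\in R$ such that, for every $r\in R$, the set $P_u$ has a subset of size $\theta^+$ orthogonal to $\F_r$. List that subset without repetitions as $\{p_{r,\alpha}:\alpha<\theta^+\}$. For $a\in[\theta^+]^{<\theta}$, let $\psi(a)$ be a bound for $\{p_{r,\alpha}:r\in R,\ \alpha\in a\}$. If $\psi(a)\le_Pp$, then $a$ is included in $\{\alpha:p_{\rho(p),\alpha}\le_Pp\}$, a set of size less than $\theta$. So $\psi$ is a Tukey map, and $P\tr[\theta^+]^{<\theta}$. By Lemma~\ref{drop} we may delete from $R$ each factor which is not below $P$. If $R'$ is what remains, then $P\te R'\times[\theta^+]^{<\theta}$.

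Otherwise, by $(*)_\theta$, for each $u\in R$ there is $r\in R$ such that $P_u$ is the union of sets $B_{u,i}$, for $i<\theta$, which are inside $\F_r$. We may take them increasing in $i$. For $p\in P$ choose $i(p)<\theta$ such that $p\in B_{u,i(p)}$ for all $u\ge\rho(p)$. Define $\psi:P\to R\times\theta\times\theta^+$ by $\psi(p)=(\rho(p),i(p),p)$. If $\psi(p)\le(u,i,\beta)$, then $p\in B_{u,i}\cap(\beta+1)$, and this set is bounded in $P$. So $R\times\theta\times\theta^+\tr P$. By Lemma~\ref{drop}, $P$ is Tukey equivalent to the product of those factors which are below it.
\end{proof}

Different sets of factors for $R'$, or different choices of $Q$, give different classes. Indeed, an infinite regular cardinal is below a finite product exactly when it is below one of the factors (see \cite{GM}), and the only ones below $[\theta^+]^{<\theta}$ are $\theta$ and $\theta^+$. It remains to note that $R'\times\theta\times\theta^+\not\tr[\theta^+]^{<\theta}$. This holds because every $\theta^+$-sequence in $R'\times\theta\times\theta^+$ has a bounded subsequence of length $\theta$.

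Combining Theorems~\ref{main} and~\ref{classes} with Lemma~\ref{largest} gives our main result. Recall that GCH can be forced while preserving supercompactness.

\begin{cor}\label{five}
Let $\kappa>\theta$ be $\kappa^+$-supercompact, with $2^\kappa=\kappa^+$. In a $\theta$-directed closed forcing extension, $\theta^{<\theta}=\theta$ and the $\theta$-directed sets of cofinality at most $\theta^+$ form exactly five Tukey classes: those of $1$, $\theta$, $\theta^+$, $\theta\times\theta^+$ and $[\theta^+]^{<\theta}$.
\end{cor}

\begin{cor}\label{ten}
If a supercompact cardinal is consistent, then it is consistent with CH that there are exactly ten Tukey classes below $\omega\times[\omega_2]^{\le\omega}$, counting its own, and that none lies strictly between $\omega_1\times\omega_2$ and $[\omega_2]^{\le\omega}$.
\end{cor}

\subsection{The top interval}
We now show that no model can remove the classes in \eqref{gap2}. Write $Q_0=[\omega_1]^{<\omega}\times[\omega_2]^{\le\omega}$. The construction depends on the value of $\mathfrak b$, the least size of an unbounded family in $\omega^\omega$ under eventual domination.

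Suppose first that $\mathfrak b\le\omega_2$. Let $S\subseteq\omega_2$ be an unbounded set of ordinals of cofinality $\omega$. Every compact subset of $S$ is countable and has a countable base of neighborhoods. The poset $\K(S)$ may be too large for our purpose, so we cut it down. Choose $N\prec H(\chi)$ of size $\omega_2$ which contains $S$, includes $\omega_2$ and an unbounded subset of $\omega^\omega$, and is such that each countable subset of $N$ is included in a countable member of $N$. As $[\omega_2]^{\le\omega}$ has cofinality $\omega_2$, such an $N$ can be built as the union of a chain of length $\omega_1$. Let $E_S=\K(S)\cap N$, a directed set of size $\omega_2$.

The next lemma adapts Todor\v{c}evi\'{c}'s argument for $\K(S)$ in \cite{Tod1}. Unbounded families have also been used to produce Tukey classes of size $\omega_1$; see \cite{RT1}.

\begin{lemma}\label{converge}
Let $X\subseteq\omega_2$ be unbounded and let $K_\alpha\in E_S$ for $\alpha\in X$. There is a closed unbounded $C\subseteq\omega_2$ with the following property. For each $\delta\in C\cap S$ there is a countable $X_0\subseteq X\cap\delta$, cofinal in $\delta$, such that $\{K_\alpha:\alpha\in X_0\}$ is bounded in $E_S$.
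\end{lemma}
\begin{proof}
Choose $C$ so that each $\delta\in C$ satisfies two requirements. First, $K_\alpha\subseteq\delta$ for all $\alpha\in X\cap\delta$. Second, whenever $W$ is a finite union of intervals with endpoints in $\delta\cup\{\omega_2\}$, the set $\{\alpha\in X:K_\alpha\subseteq W\}$ either is included in $\delta$ or meets $\delta$ cofinally.

Fix $\delta\in C\cap S$ and $\beta\in X\setminus\delta$. Let $K=(K_\beta\cap\delta)\cup\{\delta\}$, a member of $E_S$. In $N$ choose a decreasing neighborhood base $\langle U_m:m<\omega\rangle$ for $K$ in $\omega_2$, of the form $U_m=V_m\cup(\gamma_m,\delta]$. Here the $\gamma_m$ increase to $\delta$, and $V_m$ is a finite union of intervals with endpoints below $\delta$. As $K_\beta\subseteq V_m\cup(\gamma_m,\omega_2)$, there is $\alpha_m\in X\cap(\gamma_m,\delta)$ with $K_{\alpha_m}\subseteq U_m$.

Some sequence $\langle C_j:j<\omega\rangle\in N$ of compact subsets of $S$ lists every $K_{\alpha_m}$, say $K_{\alpha_m}=C_{g(m)}$. Choose $f\in N\cap\omega^\omega$ with $f(m)\ge g(m)$ for infinitely many $m$. Let
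\[ L=K\cup\bigcup\{C_j: j\le f(m)\text{ and }C_j\subseteq U_m\text{ for some }m\}. \]
Every neighborhood of $K$ includes all but finitely many of the sets $C_j$ used here. So $L$ is compact, and $L\in E_S$. It includes $K_{\alpha_m}$ whenever $f(m)\ge g(m)$.
\end{proof}

\begin{theorem}\label{top}
In ZFC, there is a directed set $P$ with $Q_0<_TP<_T[\omega_2]^{<\omega}$. If $\mathfrak b\le\omega_2$, there are $2^{\omega_2}$ pairwise Tukey incomparable such directed sets.
\end{theorem}
\begin{proof}
Assume $\mathfrak b\le\omega_2$. Let $S$ and $T$ be unbounded sets of ordinals of cofinality $\omega$, with $S\setminus T$ stationary. We show that no map $\psi:E_T\to Q_0\times E_S$ is a Tukey map. For $\alpha\in T$ write $\psi(\{\alpha\})=(a_\alpha,b_\alpha,K_\alpha)$, and choose an unbounded $X\subseteq T$ on which $a_\alpha$ is constant. Apply Lemma~\ref{converge} with $\delta\in C\cap S\setminus T$. The set $\{\{\alpha\}:\alpha\in X_0\}$ is unbounded in $E_T$, since $\sup X_0\notin T$. Its image is bounded.

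Split the ordinals of cofinality $\omega$ into stationary sets $S_{\eta,i}$, for $\eta<\omega_2$ and $i<2$. For $c:\omega_2\to2$ let $S_c=\bigcup_\eta S_{\eta,c(\eta)}$. The posets $Q_0\times E_{S_c}$ lie between $Q_0$ and $[\omega_2]^{<\omega}$, and they are pairwise incomparable. So they lie strictly between.

Now assume $\mathfrak b>\omega_2$. Choose $f_\alpha\in\omega^\omega$, for $\alpha<\omega_2$, such that $f_\alpha$ is eventually strictly below $f_\beta$ whenever $\alpha<\beta$. Let $E$ be the set of finite modifications of these functions, ordered pointwise. It is directed and has size $\omega_2$.

Given an $\omega_1$-sequence in $E$, some $f_\beta$ eventually dominates all its terms. So one finite modification of $f_\beta$ bounds uncountably many terms. It follows that every $\omega_2$-sequence in $Q_0\times E$ has an infinite bounded subsequence. Thus $Q_0\times E<_T[\omega_2]^{<\omega}$.

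On the other hand, every $Z\subseteq E$ of size $\omega_2$ is unbounded. It has a countable subset which takes the same values at each coordinate, and this subset is unbounded too. Given any map $E\to Q_0$, apply this to a set $Z$ on which the first coordinate is constant. We obtain an unbounded set with bounded image. So $Q_0<_TQ_0\times E$.
\end{proof}

In the model of Corollary~\ref{ten}, then, there are $2^{\omega_2}$ classes of cofinality at most $\omega_2$, and only five of them are countably directed. We have not decided whether ZFC alone gives infinitely many classes of size $\omega_2$. By Theorem~\ref{top}, only the case $\mathfrak b>\omega_2$ remains. Nor do we know whether Corollary~\ref{five} needs a large cardinal.

\section{Applications}\label{applications}

\subsection{Compact sets and neighborhoods}
As in \cite{GM}, a space is \emph{strongly $\omega$-bounded} if countable unions of compact sets have compact closure. For such a space $X$, the poset $\K(X)$ is $\omega_1$-directed. So is the neighborhood filter of a $P$-point, ordered by reverse inclusion. Theorem~\ref{classes} therefore applies to both.

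\begin{cor}
Assume $(*)_{\omega_1}$. Let $P$ be $\K(X)$ for a strongly $\omega$-bounded space $X$, or the neighborhood filter of a $P$-point. If $P$ has cofinality at most $\omega_2$, then it is Tukey equivalent to $1$, $\omega_1$, $\omega_2$, $\omega_1\times\omega_2$ or $[\omega_2]^{\le\omega}$.
\end{cor}

\subsection{A partition relation}
The relation $\theta^+\to(\theta^+,\alpha)^2$ says that every graph on $\theta^+$ has an independent set of size $\theta^+$ or a clique of order type $\alpha$. By the Erd\H{o}s--Rado theorem, it holds for $\alpha=\theta+1$ when $\theta^{<\theta}=\theta$. Hajnal proved that it fails for $\alpha=\theta+2$ when $2^\theta=\theta^+$. For both results see \cite{EHMR, RT2}. Todor\v{c}evi\'{c} \cite{Tod2} showed that $\omega_1\to(\omega_1,\alpha)^2$ for all countable $\alpha$ is consistent. Raghavan and Todor\v{c}evi\'{c} \cite[Question~6]{RT2} ask when the Erd\H{o}s--Rado bound can be improved at successor cardinals in general. We know of no earlier model of $\theta^+\to(\theta^+,\theta+2)^2$ with $\theta$ uncountable.

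\begin{theorem}\label{partition}
If $\theta$ is measurable and $(*)_\theta$ and $(**)_\theta$ hold, then $\theta^+\to(\theta^+,\theta\cdot\omega)^2$.
\end{theorem}
\begin{proof}
Fix a graph on $\theta^+$ with no independent set of size $\theta^+$, and let $X\subseteq\theta^+$ have size $\theta^+$. We find a clique $C\subseteq X$ of type $\theta$, and a set $X'\subseteq X$ of size $\theta^+$ lying above $C$, such that every point of $C$ is adjacent to every point of $X'$. Repeating this $\omega$ times gives a clique of type $\theta\cdot\omega$.

For $\gamma\in X$, let $F_\gamma$ be the set of neighbors of $\gamma$ in $X\cap\gamma$. Let $\F=\{F_\gamma:\gamma\in X\}$. Suppose $Y\subseteq X$ has size $\theta^+$ and is orthogonal to $\F$. For $\delta$ of cofinality $\theta$, put $\gamma_\delta=\min(Y\setminus\delta)$. Then $F_{\gamma_\delta}\cap Y$ is bounded below $\delta$. By Fodor's lemma, one bound serves for stationarily many $\delta$. The corresponding $\gamma_\delta$ form an independent set of size $\theta^+$, which is impossible.

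So, by $(*)_\theta$, some $B\subseteq X$ of size $\theta^+$ is inside $\F$. For each $\delta$ of cofinality $\theta$, cover $B\cap\delta$ by fewer than $\theta$ of its points and fewer than $\theta$ sets $F_\gamma$. The points, and the indices $\gamma<\delta$, are bounded below $\delta$. By Fodor's lemma there is $\eta$ such that, for unboundedly many $\delta$, the set $B\cap[\eta,\delta)$ is covered by fewer than $\theta$ sets $F_\gamma$ with $\gamma\ge\delta$.

By the Erd\H{o}s--Rado theorem, $B\setminus\eta$ includes a clique $C_0$ of type $\theta$. Let $\mathcal U$ be a $\theta$-complete nonprincipal ultrafilter on $C_0$. By the preceding paragraph, $X_0=\{\gamma\in X:F_\gamma\cap C_0\in\mathcal U\}$ has size $\theta^+$. The singletons and the sets $C_0\setminus F_\gamma$, for $\gamma\in X_0$, generate a proper $\theta$-complete ideal on $C_0$. Identify $C_0$ with $\theta$ and apply $(**)_\theta$. We get $C_1\subseteq C_0$ of size $\theta$ such that $|C_1\setminus F_\gamma|<\theta$ for all $\gamma\in X_0$. Some final segment $C$ of $C_1$, of size $\theta$, is included in $F_\gamma$ for $\theta^+$ many $\gamma\in X_0$. Let $X'$ be the set of these $\gamma$.
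\end{proof}

\begin{cor}
If two supercompact cardinals are consistent, then it is consistent that $\theta^+\to(\theta^+,\theta\cdot\omega)^2$ holds for a supercompact $\theta$.
\end{cor}
\begin{proof}
Start with GCH and supercompact cardinals $\theta<\kappa$. By Laver's theorem \cite{Lav}, a poset of size $\theta$ makes the supercompactness of $\theta$ indestructible by $\theta$-directed closed forcing. Being small, this poset preserves the supercompactness of $\kappa$ and the equality $2^\kappa=\kappa^+$. Now apply Theorems~\ref{main} and~\ref{partition}.
\end{proof}

\end{document}
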